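# The KPZ equation for the phase boundary of the dynamical $\Phi^4_2$ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Wick-renormalised Allen–Cahn equation in the plane, with space-time white noise of strength $\sigma$ and a fixed external field. We prove that, on space scale $\sigma^{-2}$ and time scale $\sigma^{-4}$, the boundary between the two phases converges to the Cole–Hopf solution of the KPZ equation. At zero field the limit is the Edwards–Wilkinson equation. The noise is neither smoothed nor cut off, and the convergence holds in a coupling with a polynomial rate. The proof uses no invariant measure.

## 1. Introduction

### 1.1 The result

Fix $|\mu|<2/(3\sqrt3)$, so that $f(u)=u-u^3+\mu$ has three zeros $u_-<u_*<u_+$. We study

$$\partial_tu=\Delta u+u-{:}u^3{:}+\mu+\sigma\xi ,\qquad z=(x,y),\tag{1}$$

on the plane $\mathbb R^2$ or on the cylinder $\mathbb R\times(\mathbb R/\sigma^{-2}\mathbb Z)$. Here $\xi$ is space-time white noise.

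Solutions are understood in the sense of Da Prato and Debussche [DD]. Let $X(t)=\int_0^te^{(t-s)\Delta}\xi(ds)$, $X_\eta=e^{\eta\Delta}X$ and $C_\eta=(8\pi)^{-1}\log(1/\eta)$. Let $X^{:2:}$ and $X^{:3:}$ be the limits of $X_\eta^2-C_\eta$ and $X_\eta^3-3C_\eta X_\eta$ as $\eta\to0$. A solution is $u=\sigma X+Y$, with $Y$ continuous and locally uniformly $\frac14$-Hölder in $z$, such that (1) holds with

$${:}u^k{:}=\sum_{j=0}^k\binom kj\sigma^jX^{:j:}Y^{k-j}.$$

Global solutions in infinite volume are constructed in [MW].

Without noise, (1) has the travelling wave $m(x-ct)$, where

$$m(x)=u_-+\frac{u_+-u_-}{1+e^{(u_+-u_-)x/\sqrt2}},\qquad c=\frac{u_++u_--2u_*}{\sqrt2}.$$

The speed $c$ vanishes exactly when $\mu=0$. Put

$$\varphi=-m',\qquad \psi=\frac{e^{cx}\varphi}{\int e^{cx}\varphi^2},\qquad D=\int\psi^2,\qquad\lambda=\frac c2 .$$

Both $\varphi$ and $\psi$ are positive and decay exponentially with all their derivatives. The limit equation is

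$$\partial_th=\partial_y^2h+\frac c2(\partial_yh)^2+\sqrt D\,W,\qquad h(0)=h_0,\tag{2}$$

where $W$ is space-time white noise in one space dimension. For $c\ne0$ this means that $e^{\lambda h}$ solves the Itô equation $\partial_t\mathsf Z=\partial_y^2\mathsf Z+\lambda\sqrt D\,\mathsf ZW$.

**Theorem.** *There are constants $c_2,c_4$, depending only on $\mu$, such that the following holds with $c_\sigma=c+c_2\sigma^2+c_4\sigma^4$.*

*Let $h_0$ be bounded and uniformly $\gamma$-Hölder for every $\gamma<\frac12$. In the cylinder case let it be $1$-periodic. Let $u$ solve (1) with $u(0,x,y)=m(x-h_0(\sigma^2y))$. Then $u$ can be coupled with the solution $h$ of (2), on $\mathbb R$ or on $\mathbb R/\mathbb Z$ respectively, so that for all $T,q>0$*

$$\mathbb P\Big(\sup_{t\le T\sigma^{-4}}\ \sup_B\big\|u(t)-m\big(x-c_\sigma t-h(\sigma^4t,\sigma^2y)\big)\big\|_{H^{-1}(B)}>\sigma^{1/100}\Big)=O(\sigma^q).$$

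*Here $B$ ranges over the unit discs in $\{|z|\le\sigma^{-5}\}$. If $\mu=0$, then $c_\sigma=0$ and $D=3/(2\sqrt2)$.*

In particular, let $\chi\ge0$ be a fixed mollifier. Since $\chi*m$ is strictly decreasing in $x$, the level set $\{\chi*u(t)=\chi*m(0)\}$ lies, in the region above, within $O(\sigma^{1/100})$ of the curve $x=c_\sigma t+h(\sigma^4t,\sigma^2y)$. The exponent $1/100$ is not optimised. We make no claim at fixed $\sigma$.

### 1.2 Previous results

The problem of deriving random interface motion from (1) goes back to Kawasaki and Ohta [KO]. For a driven interface the expected limit is the equation of Kardar, Parisi and Zhang [KPZ]. See [STW] for a recent physical treatment.

**One dimension.** Here the interface is a point. Its diffusive motion was established by Funaki [F95] and by Brassesco, Buttà, De Masi and Presutti [BBDP]; see also [XZZ]. Xu and Zhou [XZ25], the starting point of this paper, treated half a derivative of white noise. That equation has the local singularity of $\Phi^4_2$, but its interface is still a point.

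**Higher dimensions.** Stochastic curvature flows were derived for noise that is constant in space by Funaki [F99] and Weber [We]. Xu and Zhou [XZ26] recently allowed finitely many smooth spatial modes, for short times. Van den Bosch and Hupkes [BH] proved long-time stability of planar waves under spatially coloured noise. Gaussian fluctuations of a flat immobile interface were obtained for Glauber–Kawasaki dynamics in [FLS], and for a linearised SPDE in [F24], where the nonlinear case is treated heuristically.

**Convergence to KPZ.** This is known for many models that are given from the outset as height functions or one-dimensional particle systems [BG, GJ, DT, HQ, HX, AC, Y].

To my knowledge, the Theorem is the first derivation of the KPZ equation from a two-dimensional phase field. It also appears to be the first fluctuation limit for an interface of the $\Phi^4_2$ dynamics, even at $\mu=0$.

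### 1.3 Method

Let $\vartheta$ be the local position of the front. Over one unit of time, the conditional mean of $e^{\lambda\vartheta}$ follows the heat equation up to an error of order $\sigma^2$. There are $\sigma^{-4}$ time steps, so the errors of orders two, three and four must all be removed.

Sections 3 and 4 do this by constructing a normal form for the one-step Markov operator. There is a single quadratic obstruction, and rotation invariance shows that it vanishes when $\lambda=c/2$. Reflection symmetry makes the dangerous third-order terms total derivatives. The fourth-order terms average to a constant. Section 5 uses the normal form to prove stability and convergence together.

Microscopic Cole–Hopf transforms are due to Gärtner and were developed in [BG, DT]. Adding correctors is the classical perturbed test function method, used for one-dimensional fronts in [XZZ].

## 2. Preliminaries

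We work in the frame moving with speed $c$. Then (1) gains the term $c\,\partial_xu$, the noise stays white, and $m$ is stationary. Periodic objects are regarded as defined on $\mathbb R^2$. Throughout, $\sigma$ is small, and

$$\alpha=10^{-2},\qquad\kappa=10^{-5},\qquad\varepsilon=\sigma^{1-10\kappa},\qquad\Lambda=\sigma^{-6}.$$

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(\sigma^q)$ for every $q$.

Let $L=\sigma^{-2}$ for the cylinder and $L=\Lambda$ for the plane. Let $\xi^\circ$ be the periodic extension of $\xi$ from $[-\frac\Lambda2,\frac\Lambda2)\times[-\frac L2,\frac L2)$. Until Section 6 the dynamics is driven by $\xi^\circ$.

Write $\langle z\rangle=(1+|z|^2)^{1/2}$. For $\beta\ge0$, let $\mathcal C^s_\beta$ be the space of $v$ with $\langle z\rangle^{-\beta}v\in B^s_{\infty,\infty}$, and let $\|\cdot\|_\beta$ be the norm of $\mathcal C_\beta^{-\alpha}$. We use the standard heat-flow estimates in these spaces and the boundedness of the product $\mathcal C^{-\alpha}_\beta\times\mathcal C^{2\alpha}_{\beta'}\to\mathcal C^{-\alpha}_{\beta+\beta'}$.

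We often use the following **splitting rule**. Suppose each argument of a multilinear map has successive decompositions $R_i=a_i+R_{i+1}$. In every term whose indices sum to less than $k$, split a remainder, and repeat. If the initial index sum is at most $k$, this produces all the terms made only of $a$'s with index sum less than $k$, plus finitely many terms with index sum exactly $k$.

### 2.1 The noise

On the time interval $[0,1]$ put $\mathbf X=(X,X^{:2:},X^{:3:})$ and

$$[\mathbf X]_\beta=\max_j\sup_{t\le1}t^{(j-1)\alpha}\|X^{:j:}(t)\|_\beta .$$

**Lemma 1.** *Consider white noises on the plane, either non-periodic or with periods $(\Lambda,L)$.*

*(a) For $\beta>0$, all moments of $[\mathbf X]_\beta$ are bounded uniformly in $\sigma$. In the periodic case, $[\mathbf X]_0\le\sigma^{-\kappa}$ w.o.p.*

*(b) If two jointly Gaussian such noises agree on $\{|z|\le R\}$, with $R\geq1$, then $[\mathbf X-\mathbf X']_{7/4}=O(R^{-3/2})$ in every $L^q(\mathbb P)$.*

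*Proof.* The corresponding norms on a unit disc have moments of all orders, uniformly in the disc and the periods [MW, §5]. Summing over discs gives (a).

On $\{|z|\le R/2\}$, the Gaussian field $X-X'$ is smooth, and its $C^1$ norm is $O(e^{-R/C})$ in $L^q$. There we use the binomial identity

$$X^{:k:}=\sum_j\binom kj X'^{:j:}(X-X')^{k-j}.\tag{3}$$

Outside that disc we use (a) with $\beta=\frac14$. ∎

### 2.2 The linearised flow

Let $\mathsf A=\partial_x^2+c\,\partial_x+f'(m)$, $S^t=e^{t(\mathsf A+\partial_y^2)}$ and $S=S^1$. Let $p_t$ be the kernel of $e^{t\partial_y^2}$, and put $\pi v(y)=\int\psi(x)v(x,y)\,dx$. We write $\varphi g$ for $\varphi(x)g(y)$. We have $\mathsf A\varphi=0$, $\mathsf A^*\psi=0$ and $\int\varphi\psi=1$. Hence

$$S^t(\varphi g)=\varphi\,(p_t*g),\qquad \pi S^tv=p_t*\pi v .$$

**Lemma 2.** *Let $n\ge1$, and let $v$ have norm at most $1$ in $\mathcal C^{-s}_\beta$ for some $s>0$. Put $g=p_n*\pi v$, and let $g_{<i}$ be its Taylor polynomial at $0$ of degree less than $i$. Then*

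$$\|S^nv-\varphi g\|_\beta\le Ce^{-n/C},\qquad |g^{(i)}(y)|\le Cn^{(\beta-i)/2}\langle y/\sqrt n\rangle^\beta,\tag{4}$$

$$\|\varphi(g-g_{<i})\|_{i+\beta}\le Cn^{(\beta-i)/2}\qquad(i\ge0),\tag{5}$$

$$\|S^nv-\varphi g_{<\lceil b\rceil}\|_b\le Cn^{(\beta-b)/2}\qquad(b\ge\beta).\tag{6}$$

*Proof.* Let $k_t(x,x')=e^{t\mathsf A}(x,x')-\varphi(x)\psi(x')$. These kernels form a semigroup. The classical linear stability of bistable fronts [He, §5.4] says that their operator norms on $L^\infty$ decay exponentially.

Choose $t_0$ for which this norm is at most $\frac14$. Since $|k_{t_0}(x,x')|\le Ce^{-|x-x'|/C}$, for small $\eta>0$ we have

$$\sup_x\int|k_{t_0}(x,x')|e^{\eta|x-x'|}dx'\le\tfrac12.$$

This norm is submultiplicative, so it also decays exponentially in $t$. Convolution with $p_t$ costs at most $C\langle t\rangle^{\beta/2}$ in weight $\beta$, and $S^{1/2}$ maps $\mathcal C^{-s}_\beta$ into weighted $L^\infty$. This gives the first bound in (4). The second is the usual heat kernel estimate.

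Write $g(y)=n^{\beta/2}\Gamma(y/\sqrt n)$. Every derivative of $\Gamma$ is $O(\langle a\rangle^\beta)$ at the point $a$. Treating $|a|\le1$ and $|a|>1$ separately gives

$$|\Gamma-\Gamma_{<i}|(a)\le C|a|^i\langle a\rangle^\beta,\qquad|\Gamma-\Gamma_{<\lceil b\rceil}|(a)\le C|a|^b.$$

These imply (5) and (6). ∎

### 2.3 Fronts and one time step

Write $m_\theta(x,y)=m(x-\theta(y))$. For $\gamma\in\{\frac12,1\}$, let $\mathcal G_\gamma(\delta)$ be the set of $u$ for which some $\theta\in C^{1,1}(\mathbb R)$ satisfies

$$\|u-m_\theta\|_0\le\delta,\qquad|\theta'|,|\theta''|\le\delta,\qquad|\theta(y)-\theta(y')|\le\delta|y-y'|^\gamma .$$

Call $u$ *centred* if also $|\theta(0)|\le\delta$. In that case $\|u-m\|_\gamma\le C\delta$. We write $\mathcal G=\mathcal G_{1/2}$; the case $\gamma=1$ is used only once.

**Lemma 3.** *Let $\delta$ be small and $u\in\mathcal G_\gamma(\delta)$. Suppose either that $\mathbf X=0$, or that $[\mathbf X]_0\le\sigma^{-\kappa}$ and $\delta\ge\sigma^{1-\kappa}$. Then the solution started from $u$ exists on $[0,1]$ and satisfies $\|u(t)-m_\theta\|_0\le C\delta$. If $u=m+w$ is centred, then*

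$$\Big\|u(1)-m-\sum_{1\le d<k}V_d\Big\|_{k\gamma}\le C\delta^k,\qquad1\le k\le5.\tag{7}$$

*Each $V_d$ is a fixed finite sum of multilinear maps of $w$ and the $\sigma^jX^{:j:}$. It has total degree $d$, where $w$ has degree $1$ and $\sigma^jX^{:j:}$ has degree $j$. For any weights on the arguments, these maps are bounded into $\mathcal C^{-\alpha}$ with the sum of those weights. Finally,*

$$V_1=Sw+\sigma N,\qquad N=X(1)+\int_0^1S^{1-s}f'(m)X(s)\,ds=\int_0^1S^{1-s}\xi(ds).$$

*Proof.* Use the norms $|||Y|||_\beta=\sup_{t\le1}\big(\|Y(t)\|_\beta+t^{2\alpha}\|Y(t)\|_{\mathcal C^{2\alpha}_\beta}\big)$. Write $u(t)=m_\theta+\sigma X+\tilde Y$. Then

$$\big(\partial_t-\Delta-c\,\partial_x-f'(m_\theta)\big)\tilde Y=\partial_y^2m_\theta+\sigma f'(m_\theta)X-3m_\theta\,{:}(\sigma X+\tilde Y)^2{:}-{:}(\sigma X+\tilde Y)^3{:}.$$

The coefficients are bounded in $C^1$. The initial value and the source terms are $O(\delta)$, and all time singularities are integrable. A contraction argument gives a solution with $|||\tilde Y|||_0\le C\delta$.

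In the centred case, $Y=m_\theta-m+\tilde Y$ satisfies $|||Y|||_\gamma\le C\delta$ and $|||Y|||_0\le C$. It solves

$$Y(t)=S^tw+\int_0^tS^{t-s}\big[\sigma f'(m)X-3m\,{:}(\sigma X+Y)^2{:}-{:}(\sigma X+Y)^3{:}\big]ds .$$

Define $Y_d$ recursively by matching terms of degree $d$. Put $V_1=\sigma X(1)+Y_1(1)$, and $V_d=Y_d(1)$ for $d\geq 2$. Each monomial in the integral is a bounded multilinear map under which weights add.

We claim that $|||Y-\sum_{d<k}Y_d|||_{k\gamma}\le C\delta^k$. For $k=1$ this is known. For $k=2$, estimate the nonlinear terms directly, placing one factor of $Y^3$ in weight $0$. For $k\ge3$, apply the splitting rule to each nonlinear monomial. Only remainders of index less than $k$ occur, so induction applies. ∎

Lemmas 2 and 3 also hold, with the same proofs, for the weights $\langle y\rangle^\beta$ in place of $\langle z\rangle^\beta$.

### 2.4 The phase

We use a local version of the Fermi coordinate of [F95]. Fix an even probability density $\varrho\in C_c^\infty(-1,1)$, and let $\ell(v)=\int\varrho\,\pi v\,dy$. For $u\in\mathcal G_\gamma(\delta)$, define $\vartheta(u)$ as the zero of

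$$a\longmapsto\ell\big(u(\cdot+a,\cdot)-m\big).$$

This function is $O(\delta)$-close in $C^1(\mathbb R)$ to $a\mapsto\ell(m(\cdot+a-\theta(0))-m)$. The latter is strictly decreasing and has slope $-1$ at its zero. So $\vartheta(u)$ exists and is unique.

For any functional $F$, write $F(y;u)=F(u(\cdot,\cdot+y))$, and let $\partial_yF$ be the derivative at $y=0$. In the equation defining $\vartheta$, translations can be moved onto the Schwartz function $\psi(x)\varrho(y)$. By the implicit function theorem, $\vartheta(y;m+w)$ is therefore smooth in $(y,w)$ near $(0,0)$ in $\mathbb R\times\mathcal C^{-s}_\beta$, for all $s,\beta$. Its linear part in $w$ is $\varrho*\pi w(y)$. In particular, on $\mathcal G_\gamma(\delta)$,

$$|\vartheta(y;u)-\theta(y)|\le C\delta,\qquad|\partial_y^i\vartheta(y;u)|\le C_i\delta\quad(i\ge1).$$

Put $Z=e^{\lambda\vartheta}$ and $\Theta=(Z-1)/\lambda$, with $\Theta=\vartheta$ if $\lambda=0$.

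Let $\Phi(u)$ be the solution at time $1$ driven by $\xi^\circ$, where $\mathbf X$ is replaced by $0$ if $[\mathbf X]_0>\sigma^{-\kappa}$. Define

$$\mathcal PF(u)=\mathbb EF(\Phi(u)),\qquad\mathcal HF(u)=\int p_1(y)F(y;u)\,dy .$$

Both operators preserve constants. Both commute with translations and with the reflection $y\mapsto-y$.

## 3. Observables

A *$j$-form* is a symmetric $j$-linear form $B$. We write $B(v)=B(v,\dots,v)$. It has *reach* $r$ if it is bounded on $\prod_i\mathcal C^{-\alpha}_{\beta_i}$ whenever $\sum\beta_i<r$. It is *smooth* if this remains true with $\alpha$ replaced by any $s>0$.

**Definition.** An *observable* is a functional $F=F_\sigma$, defined on $\mathcal G(A\varepsilon)$ for each fixed $A$ and small $\sigma$, with two properties.

1. It satisfies $F(u(\cdot-a,\cdot))=e^{\lambda a}F(u)$ and is invariant under $y\mapsto-y$.
2. There are $j$-forms $F_{jk}$, independent of $\sigma$, such that for centred $m+w\in\mathcal G(A\varepsilon)$,
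$$F(m+w)=\sum_{j+2k\le4}\sigma^{2k}F_{jk}(w)+O_A(\varepsilon^5).\tag{8}$$
The forms $F_{j0}$ have reach $r$ and the forms $F_{j1}$ have reach $r'$, where $r\ge4$ and $r\ge r'\ge2$.

We then say that $F$ has reach $(r,r')$. It has *order* $d$ if $F_{jk}=0$ whenever $j+2k<d$. In that case $|F|\le C\varepsilon^dZ$, and the *leading polynomial* of $F$ is $F_{[d]}=\sum_{j+2k=d}F_{jk}$.

For a polynomial $P$ put $\mathcal P_0P(v)=\mathbb EP(Sv+N)$, where $N$ is built from non-periodic noise.

**Lemma 4.** *If $F$ is an observable of order $d$ and reach $(r,r')$, then so is $\mathcal PF$, and $(\mathcal PF)_{[d]}=\mathcal P_0F_{[d]}$. The coefficients of $\mathcal PF$ are obtained from those of $F$ by formulas that do not involve $\Lambda$ or $L$.*

*Proof.* Property 1 is inherited from $F$. Insert (7) into (8). Apply the splitting rule to $F_{j0}$ up to index $5$, and to $F_{j1}$ up to index $3$. The remainders have total weight $\frac52<r$ and $\frac32<r'$ respectively, so they contribute $O(\varepsilon^5)$.

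What is left is a polynomial in $w$, $\sigma^2$ and the noise, of total degree at most $4$. By Lemma 1(a), removing the truncation of $\mathbf X$ changes its expectation by $O(\sigma^5)$. Terms of odd degree in the noise have mean zero, by the symmetry $\xi\mapsto-\xi$.

In the terms of noise degree $2$ or $4$, replace the periodic noise, one factor at a time, by a non-periodic noise that agrees with it on $\{|z|\le\sigma^{-2}/2\}$. Give the difference weight $\frac74$, and give the other noise factors a small positive weight. A term coming from $F_{j0}$ contains at most two factors $w$, so its total weight is below $4$. A term coming from $F_{j1}$ contains none, so its total weight is below $2$. By Lemma 1(b), the replacement costs $O(\sigma^2\cdot\sigma^3)$.

This gives (8) for $\mathcal PF$. The reach is preserved because the noise has moments in every positive weight. The terms of lowest degree involve only $V_1$, which gives the leading polynomial. ∎

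Call a polynomial $P$ *invariant* if $P(v+a\varphi)=P(v)$ for all $a\in\mathbb R$ and $P$ is unchanged by $y\mapsto-y$. We require these identities for test functions $v$. By cutoff, they extend to smooth functions whose growth is within the reach of $P$. If the forms of $P$ are smooth, they extend by mollification to distributions.

**Lemma 5.** *(a) Each form in the leading polynomial of an observable is invariant.*

*(b) Let $P=\sum_{j+2k=d}B_{jk}$ be smooth and invariant, with $d\le4$ and reaches as in the Definition. Then*

$$\widehat P(u)=\sigma^dZ(u)\,P\big(\sigma^{-1}[u(\cdot+\vartheta(u),\cdot)-m]\big)$$

*is an observable of order $d$, with the same reach and with leading polynomial $P$.*

*Proof.* (a) Translating $m+\sigma v$ by $\sigma a$ gives $m+\sigma(v+a\varphi)+O(\sigma^2)$. Apply Property 1 and (8), divide by $\sigma^d$, and let $\sigma\to0$. Then separate the homogeneous parts in $(v,a)$. Reflection is treated in the same way.

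(b) Property 1 is clear. The map $w\mapsto(m+w)(\cdot+\vartheta(m+w),\cdot)-m$ is $C^5$ from a neighbourhood of $0$ in $\mathcal C^{-\alpha}_{1/2}$ into $\mathcal C^{-7}_{1/2}$. Its linear part is $w-\ell(w)\varphi$. Each of its Taylor coefficients is a sum of terms $\partial_x^iw$ or $\partial_x^{i+1}m$, multiplied by scalar forms of infinite reach. Taylor's formula gives (8) with the stated reach. The leading polynomial is $P(v-\ell(v)\varphi)=P(v)$. ∎

These proofs also show that the error constants for $\widehat P$ and $\mathcal P\widehat P$ are bounded linearly by finitely many norms of the forms of $P$.

### Symbols

The *symbol* of a $j$-form $B$ of reach $r$ is the formal series

$$\sum_{i_1+\dots+i_j<r}B(\varphi y^{i_1},\dots,\varphi y^{i_j})\,\frac{k_1^{i_1}\cdots k_j^{i_j}}{i_1!\cdots i_j!}.$$

If $B$ is invariant, its symbol is symmetric, even under $k\mapsto-k$, and divisible by $k_1\cdots k_j$. Replacing $B$ by $B\circ S$ multiplies the symbol by $e^{k_1^2+\dots+k_j^2}$.

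A *monomial* is a functional $Z\prod_{a=1}^j\partial_y^{i_a}\vartheta$ with all $i_a\ge1$. If $\sum i_a$ is even, it is an observable of order $j$ and infinite reach. Its leading symbol is the symmetrisation of $\prod_a k_a^{i_a}$, multiplied by the invertible even series $\prod_a\int\varrho(y)e^{k_ay}dy$.

Consequently, every symmetric even series divisible by $k_1\cdots k_j$ agrees, to any prescribed degree, with the leading symbol of a finite combination of monomials. Applying $\partial_y$ to a monomial multiplies its leading symbol by $k_1+\dots+k_j$.

**Lemma 6.** *Let $F$ be an observable of order $d\in\{2,3\}$. Suppose $F_{[d]}$ has degree at most $j$, with $j\ge1$, and let $B$ be its $j$-form. Assume that the symbol of $B$ has no terms of degree less than $s$, and that one of the following holds:*

*(i) $s\ge6$ and $B$ has reach $2s-2$;*

*(ii) $j=1$, $s=4$ and $B$ has reach $4$.*

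*Then $B^*=\sum_{n\ge1}B\circ S^n$ is a smooth invariant form of reach $s-2$. Put $K=F+\widehat{B^*}$, with the lift taken at order $d$. Then $F+(\mathcal P-1)K$ has order $d$, and its leading polynomial has degree less than $j$.*

*Proof.* Let $v_1,\dots,v_j$ have norm $1$ in weights $\beta_1,\dots,\beta_j$ and in any negative regularity. Assume $\beta=\sum\beta_a<s-2$.

In case (i), (4) lets us replace each $S^nv_a$ by $\varphi g_a$ at exponentially small cost. Apply the splitting rule to the Taylor expansions of the $g_a$, up to index $s$. The terms of index sum less than $s$ vanish by the assumption on the symbol. The other terms have total weight at most $s+\beta<2s-2$. By (4) and (5) they are $O(n^{(\beta-s)/2})$, which is summable.

In case (ii), choose $b$ with $\max(3,\beta+2)<b<4$. Since $B(\varphi g_{<4})=0$, (6) gives $|B(S^nv_1)|\le Cn^{(\beta-b)/2}$, which is summable.

In both cases $B^*$ is invariant, because $S\varphi=\varphi$ and $S$ commutes with reflection. Finally,

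$$F+(\mathcal P-1)K=\mathcal PF+(\mathcal P-1)\widehat{B^*}.$$

By Lemma 4, the $j$-form in its leading polynomial is $B\circ S+B^*\circ S-B^*=0$. ∎

## 4. The normal form

**Proposition 7.** *There are constants $\rho_2,\rho_4$ depending only on $\mu$, and functionals $K,G,J,E$, such that with $\rho=\rho_2\sigma^2+\rho_4\sigma^4$,*

$$(\mathcal P-\mathcal H)\Theta+(\mathcal P-1)K=\rho(Z+\lambda K)+\partial_y^2G+\partial_yJ+E.\tag{9}$$

*On $\mathcal G(A\varepsilon)$, for each fixed $A$,*

$$|K|+|G|+|\partial_y^2G|\le C\varepsilon^2Z,\qquad|J|+|\partial_yJ|\le C\varepsilon^3Z,\qquad|E|\le C\sigma^{4.012}Z.$$

*Moreover $K=K_2+O(\varepsilon^3Z)$, where $K_2$ is an observable of order $2$ and reach $(10,10)$.*

*Proof.* Start with $F=(\mathcal P-\mathcal H)\Theta$. At each step we add a term $(\mathcal P-1)K'$ to $F$, or subtract a term of the kind on the right of (9). We keep calling the result $F$. The final $K$ is the sum of the correctors $K'$.

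**Step 0: the initial drift.** Translation by $a$ maps $\Theta$ to $e^{\lambda a}\Theta$ plus a constant. Hence $F$ has Property 1.

The expansion in Lemma 4 does not use Property 1, so it applies to $\mathcal P\Theta$. For $\mathcal H\Theta$, apply Taylor's formula to $\Theta(y;m+w)$ when $|y|\le\varepsilon^{-1/2}$, using $\|w(\cdot,\cdot+y)\|_{1/2}\le C\varepsilon\langle y\rangle^{1/2}$. The remaining $y$ are negligible, because $p_1$ is Gaussian and $|\Theta(y;u)|\le Ce^{|y|}$. Thus $F$ is an observable of infinite reach. Its constant term vanishes, and so does its linear term, because $\pi S=p_1*\pi$. So $F$ has order $2$.

We claim that

$$F_{20}(\varphi y,\varphi y)=0.\tag{10}$$

Let $\Phi_0$ be the noiseless time-one map. The form $F_{20}$ involves no noise. The same expansions, with $\gamma=1$ and $\mathbf X=0$, therefore give

$$\Theta(\Phi_0u)-\mathcal H\Theta(u)=F_{20}(u-m)+O(\delta^3)$$

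for centred $u\in\mathcal G_1(\delta)$. Take the tilted wave

$$u_a=m\big((x-ay)/\sqrt{1+a^2}\big).$$

It is centred in $\mathcal G_1(C|a|)$, and $u_a-m=a\varphi y+O(a^2)$ in weight $2$. By rotation invariance in the original frame, $\Phi_0$ translates $u_a$ in $x$ by $c(\sqrt{1+a^2}-1)$. Also $\vartheta(y;u_a)=\vartheta(u_a)+ay$. For $\lambda\neq0$ it follows that

$$\Theta(\Phi_0u_a)-\mathcal H\Theta(u_a)=\frac{Z(u_a)}\lambda\Big(e^{\lambda c(\sqrt{1+a^2}-1)}-e^{\lambda^2a^2}\Big)=\Big(\frac c2-\lambda\Big)a^2+O(|a|^3).$$

For $\lambda=0$ the left side is zero. Since $\lambda=c/2$, (10) follows.

**Step 1: second order.** By Lemma 5(a) and (10), the symbol of $F_{20}$ is $k_1k_2Q$, where $Q$ is symmetric and even and $Q(0)=0$. Such a $Q$ is a series without constant term in $(k_1+k_2)^2$ and $k_1^2+k_2^2$. Hence

$$Q=(k_1+k_2)^2Q_1-(e^{k_1^2+k_2^2}-1)Q_2$$

for some symmetric even series $Q_1,Q_2$.

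Choose combinations $G$ and $K'$ of quadratic monomials whose leading symbols agree with $k_1k_2Q_1$ and $k_1k_2Q_2$ below degree $12$. Replace $F$ by $F+(\mathcal P-1)K'-\partial_y^2G$. The symbol of the new $F_{20}$ vanishes below degree $12$.

Apply Lemma 6(i) with $s=12$. The leading polynomial becomes a constant, which we call $\rho_2$. Let $K_2$ be the sum of the correctors so far, and subtract $\rho_2\sigma^2(Z+\lambda K_2)$. Now $F$ has order $3$ and reach $(10,10)$.

**Step 2: third order.** The symbol of $F_{30}$ is symmetric, even and divisible by $k_1k_2k_3$. Its only possible term below degree $6$ is therefore a multiple of $k_1k_2k_3(k_1+k_2+k_3)$. Remove this term by subtracting a multiple of $\partial_y(Z(\partial_y\vartheta)^3)$. Then apply Lemma 6(i) with $s=6$. Now $F_{30}=0$, and $F$ has reach $(4,4)$.

Below degree $4$, the symbol of $F_{11}$ is a multiple of $k_1^2$. Remove it by subtracting a multiple of $\sigma^2\partial_y(Z\partial_y\vartheta)$, and apply Lemma 6(ii). Now $F$ has order $4$ and reach $(4,2)$. The two subtracted terms define $\partial_yJ$.

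**Step 3: fourth order.** Let $P=(\mathcal PF)_{[4]}=\mathcal P_0F_{[4]}$. This polynomial is smooth and invariant. It is continuous on $\mathcal C^{-\alpha}_{3/4}$, since $4\cdot\frac34<4$ and $2\cdot\frac34<2$. We have

$$\mathcal P_0^nP(v)=\mathbb EP(S^nv+N_n),\qquad N_n=\int_0^nS^s\xi(ds).$$

We show that, along powers of $2$, $N_n$ converges modulo multiples of $\varphi$, in $L^4(\mathbb P;\mathcal C^{-\alpha}_{3/4})$ and at rate $n^{-1/8}$. Apply (4) on each unit time interval. This shows that

$$N_n-\varphi\int_1^np_s*\pi\xi(ds)$$

converges exponentially fast. The noise $\pi\xi$ is $\sqrt D$ times a white noise. By scaling, $g_l=\int_l^{2l}p_s*\pi\xi(ds)$ has the law of $l^{1/4}g_1(\cdot/\sqrt l)$, and $g_1$ is a smooth stationary Gaussian process. Hence

$$\Big\|\sup_{y\ne0}\frac{|g_l(y)-g_l(0)|}{|y|^{3/4}}\Big\|_{L^4}\le Cl^{-1/8}.$$

Summing over dyadic $l$ proves the convergence. Call the limit $N_\infty$, and put $\rho_4=\mathbb EP(N_\infty)$.

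By (6), $S^nv$ lies within $Cn^{-1/8}\|v\|_{1/2}$ of a multiple of $\varphi$ in weight $\frac34$. Invariance of $P$ now gives, for $n$ a power of $2$,

$$|\mathcal P_0^nP(v)-\rho_4|\le Cn^{-1/8}(1+\|v\|_{1/2})^4.\tag{11}$$

Let $M\asymp\sigma^{-1/10}$ be a power of $2$, and put $P^*=\sum_{0\le n<M}\mathcal P_0^nP$. In weight $\beta$, the norm of $S^n$ is $O(n^{\beta/2})$ and the $L^4$ norm of $N_n$ is $O(n^{1+\beta/2})$. So every admissible norm of the forms of $P^*$ is $O(M^7)$.

Use the corrector $K'=F+\widehat{P^*}$. It is $O(M^7\varepsilon^4Z)=O(\varepsilon^3Z)$. At a centred state $m+w$, Lemmas 4 and 5 and (11) give

$$F+(\mathcal P-1)K'=\sigma^4\,\mathcal P_0^MP(w/\sigma)+O(M^7\varepsilon^5)=\rho_4\sigma^4Z+O(M^{-1/8}\varepsilon^4+M^7\varepsilon^5).$$

The error is $O(\sigma^{4.012})$. By Property 1 it is $O(\sigma^{4.012}Z)$ on all of $\mathcal G(A\varepsilon)$. Finally, $\rho K-\rho_2\sigma^2K_2=O(\varepsilon^5Z)$, and we absorb this difference into $E$. ∎

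## 5. Comparison with the stochastic heat equation

Assume $\lambda\ne0$ until §5.5. Let $\mathcal T=\lceil T\sigma^{-4}\rceil$ and $\mathbb T_L=\mathbb R/L\mathbb Z$.

In the plane case, replace $h_0$ for now by a $\sigma^2L$-periodic function: restrict it to $[-\sigma^2L/4,\sigma^2L/4]$ and extend by reflection. In both cases, mollifying $h_0(\sigma^2\cdot)$ with $\varrho$ shows that the initial state satisfies $u_0\in\mathcal G(C\sigma^{1-\kappa})$.

Define $u_{n+1}=\Phi(u_n)$, using the noise $\xi^\circ$ on $(n,n+1]$. Let $\mathcal F_t$ be the filtration of this noise. Write $\vartheta_n(y)=\vartheta(y;u_n)$, and put

$$\bar Z_n(y)=(1+\lambda\rho)^{-n}Z(y;u_n),\qquad A_n(y)=(1+\lambda\rho)^{-n}(Z+\lambda K)(y;u_n).$$

Stop the chain at

$$\tau=\min\big\{n:\ u_n\notin\mathcal G(\varepsilon),\ \text{ or }\ \bar Z_n(y)\notin[\sigma^\kappa,\sigma^{-\kappa}]\text{ for some }y\big\}.$$

By Lemma 3, for all $n\le\tau$,

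$$u_n\in\mathcal G(C\varepsilon),\qquad\tfrac12\sigma^\kappa\le\bar Z_n\le2\sigma^{-\kappa},\qquad A_n=\bar Z_n(1+O(\varepsilon^2)).\tag{12}$$

### 5.1 The coupling

Let $D_\circ=D+O(e^{-\Lambda/C})$ be the squared $L^2$ norm, over one period, of the $\Lambda$-periodisation of $\psi$. For $t\in(n,n+1]$ put

$$W(t,y)=D_\circ^{-1/2}\int\psi(x-\vartheta_n(y))\,\xi^\circ(t,x,y)\,dx,$$

with $\vartheta_n$ replaced by $0$ when $n\ge\tau$. Given $\mathcal F_n$, this is a white noise on $(n,n+1]\times\mathbb T_L$. Hence $W$ is a white noise on $\mathbb R_+\times\mathbb T_L$.

Let $\varsigma=\lambda\sigma\sqrt D$, and let $\mathsf Z$ solve

$$\partial_t\mathsf Z=\partial_y^2\mathsf Z+\varsigma\,\mathsf ZW,\qquad\mathsf Z_0(y)=e^{\lambda h_0(\sigma^2y)}.$$

By scaling, $\mathsf Z_t(y)=\exp(\lambda h^\circ(\sigma^4t,\sigma^2y))$, where $h^\circ$ solves (2) on a circle of length $\sigma^2L\ge1$.

The standard moment estimates [Wa] give, for $s,t\le\mathcal T$ and every $q\geq 2$,

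$$\|\mathsf Z_t(y)\|_{L^q}\le C,\qquad\|\mathsf Z_t(y)-\mathsf Z_s(y')\|_{L^q}\le C\big(\sigma^2|t-s|^{1/2}+\sigma^2|y-y'|\big)^{2/5}.\tag{13}$$

All negative moments of $\mathsf Z_t(y)$ are also bounded. We recall the argument of Moreno Flores [MF], after Talagrand, to show that the bound is uniform in $L$.

Mollify the noise in space. By the Feynman–Kac formula, $U=\log\mathsf Z_t(y)$ is convex along Cameron–Martin directions. The mean of $\mathsf Z_t(y)$ is bounded below. The chaos expansion bounds the second moments of $\mathsf Z_t(y)$ and of its Malliavin derivative. By the Paley–Zygmund and Markov inequalities, the event $\{U\ge-C,\ \|\nabla U\|\le C\}$ has probability at least $1/C$. Within Cameron–Martin distance $a$ of this event, convexity gives $U\ge-C-Ca$. Gaussian isoperimetry now gives a uniform Gaussian lower tail for $U$, and the mollification can be removed.

Kolmogorov's criterion and a union bound then show that, w.o.p. on $[0,\mathcal T]\times\mathbb T_L$,

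$$\sigma^{\kappa/2}\le\mathsf Z\le\sigma^{-\kappa/2},\quad\text{and $\mathsf Z$ oscillates by at most $\sigma^{1/2}$ on unit boxes.}\tag{14}$$

### 5.2 The discrete equation

With $\Psi=Z+\lambda K$, identity (9) becomes

$$\mathcal P\Psi=(1+\lambda\rho)\mathcal H\Psi-\lambda(\mathcal H-1)(K+\rho\Psi)+\lambda(\partial_y^2G+\partial_yJ+E).$$

Note that $\mathcal H-1=\partial_y^2\int_0^1p_s*(\cdot)\,ds$. Therefore, for $n<\tau$,

$$A_{n+1}=p_1*A_n+\varsigma\int_n^{n+1}\varrho*p_{n+1-s}*\big(\bar Z_nW(ds)\big)+\bar Z_n\zeta_n+\partial_y^2G_n+\partial_yJ_n+E_n.\tag{15}$$

Here $\zeta_n$ is defined by requiring the second and third terms to add up to $A_{n+1}-\mathbb E[A_{n+1}|\mathcal F_n]$. The functions $G_n,J_n,E_n$ obey the bounds of Proposition 7 with $Z$ replaced by $\sigma^{-\kappa}$.

**Lemma 8.** *Let $q\ge2$. Conditionally on $\mathcal F_n$, and on $\{n<\tau\}$, the field $\zeta_n$ has mean zero, $\|\zeta_n(y)\|_{L^q}\le C\varepsilon^2$, and*

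$$\Big\|\int_{\mathbb T_L}g\,\zeta_n\,dy\Big\|_{L^q}\le C\varepsilon^2\sigma^{-1/2}\|g\|_{L^2(\mathbb T_L)}+C\varepsilon^3\|g\|_{L^1(\mathbb T_L)}$$

*for every $\mathcal F_n$-measurable $g$.*

*Proof.* Translate so that $n=0$, $y=0$ and $\vartheta_n(0)=0$. By (7) and the last assertion of Proposition 7,

$$\Psi(u_{n+1})=1+\lambda\ell(Sw)+\lambda\sigma\ell(N)+\mathcal Q+O(\varepsilon^3)\quad\text{in }L^q.$$

Here $\mathcal Q$ is a polynomial of total degree two in $w$, $\sigma$ and the noise, bounded for all total weights below $10$.

In $\zeta_n(0)$, the term with $\ell(N)$ combines with the stochastic integral in (15). The result is $\lambda\sigma$ times the integral against $\xi^\circ$ of

$$(\varrho*p_{1-s})(y')\Big[\frac{\psi(x)}{1+\lambda\rho}-\sqrt{D/D_\circ}\;e^{\lambda\vartheta_n(y')}\psi(x-\vartheta_n(y'))\Big].$$

Since $|\vartheta_n(y')|\le C\varepsilon|y'|$, this kernel and its periodisation have $L^2$ norm $O(\varepsilon)$. Hence $\|\zeta_n(0)\|_{L^q}\le C\varepsilon^2$.

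Now resample the noise outside the strip $|y'|\le\sigma^{-1}$, taken modulo $L$. The Gaussian integral changes by a superpolynomially small amount. By Lemma 1(b), $\mathcal Q$ changes by $O(\varepsilon^2\sigma^{3/2})$.

Let $\zeta'(y)$ be the conditional expectation of $\zeta_n(y)$ given $\mathcal F_n$ and the noise in the strip around $y$. It has mean zero, and we have shown that

$$\|\zeta'(y)\|_{L^q}\le C\varepsilon^2,\qquad\|\zeta_n(y)-\zeta'(y)\|_{L^q}\le C\varepsilon^3.$$

Cut $\mathbb T_L$ into arcs $I$ of length between $\sigma^{-1}$ and $2\sigma^{-1}$. The variables $\int_Ig\zeta'$ fall into boundedly many families, each consisting of independent variables. The Marcinkiewicz–Zygmund inequality bounds the $L^q$ norm of their sum by

$$C\varepsilon^2\Big(\sum_I\|g\|_{L^1(I)}^2\Big)^{1/2}\le C\varepsilon^2\sigma^{-1/2}\|g\|_{L^2}.$$

The triangle inequality handles $\zeta_n-\zeta'$. ∎

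### 5.3 Moment estimates

Iterating (15) gives, on $\{n\le\tau\}$,

$$A_n=p_n*A_0+\varsigma\int_0^n\varrho*p_{n-s}*\big(\mathbf 1_{s<\tau}\bar Z_{\lfloor s\rfloor}W(ds)\big)+\mathcal E_n,\tag{16}$$

$$\mathcal E_n=\sum_{i<n}\mathbf 1_{i<\tau}\;p_{n-1-i}*\big(\bar Z_i\zeta_i+\partial_y^2G_i+\partial_yJ_i+E_i\big).$$

Write $\nabla_bg=g(\cdot+b)-g$. For $0<t\le\mathcal T$, the heat kernel on $\mathbb T_L$ satisfies

$$\|\partial_y^kp_t\|_{L^1}\le Ct^{-k/2},\qquad\|p_t\|_{L^2}\le Ct^{-1/4}.$$

Applying $\nabla_b$ multiplies these bounds by $C|b|^{1/2}t^{-1/4}$. In addition,

$$\int_0^\infty\|\nabla_bp_t\|_{L^2}^2\,dt\le C|b|,\qquad\int_0^\infty\|\varrho*p_t-p_t\|_{L^2}^2\,dt\le C.\tag{17}$$

In $\mathcal E_n$, bound the term $i=n-1$ pointwise. In the other terms, move the derivatives onto the kernel. For the terms with $\zeta_i$, use Burkholder's inequality and Lemma 8. For $n\le\mathcal T$ this gives the following $L^q$ bounds, each to be multiplied by $C\sigma^{-\kappa}$.

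| Term | Contribution to $\mathcal E_n(y)$ | Contribution to $\langle b\rangle^{-1/2}\nabla_b\mathcal E_n(y)$ |
|---|---|---|
| $E$ | $\sigma^{0.012}$ | $\sigma^{1.012}$ |
| $\partial_yJ$ | $\varepsilon^3\sigma^{-2}$ | $\varepsilon^3\sigma^{-1}$ |
| $\partial_y^2G$ | $\varepsilon^2\log(1/\sigma)$ | $\varepsilon^2$ |
| $\bar Z\zeta$ | $\varepsilon^2\sigma^{-3/2}+\varepsilon^3\sigma^{-2}$ | $\varepsilon^2\sigma^{-1/2}\log(1/\sigma)+\varepsilon^3\sigma^{-1}$ |

Hence

$$\|\mathcal E_n(y)\|_{L^q}\le C\sigma^{0.012-\kappa},\qquad\|\nabla_b\mathcal E_n(y)\|_{L^q}\le C\sigma\langle b\rangle^{1/2}.$$

We also have $A_0=\mathsf Z_0+O(\sigma^{1-\kappa})$ and $|\nabla_bA_0|\le C\sigma^{1-\kappa}\langle b\rangle^{1/2}$. Apply Burkholder's inequality and (17) to the integral in (16), and use (12). This gives

$$\|\mathbf 1_{n\le\tau}\nabla_b\bar Z_n(y)\|_{L^q}\le C\sigma^{1-\kappa}\langle b\rangle^{1/2}.\tag{18}$$

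Next put $d_n=\sup_y\|\mathbf 1_{n\le\tau}(\bar Z_n-\mathsf Z_n)(y)\|_{L^q}$. On $\{n\le\tau\}$, the factor $\mathbf 1_{s<\tau}$ may be inserted in the mild equation for $\mathsf Z_n$. Subtract that equation from (16). Removing $\varrho$ costs $O(\sigma^{1-\kappa})$ by (17). Replacing $\mathsf Z_s$ by $\mathsf Z_{\lfloor s\rfloor}$ costs $O(\sigma^{4/5})$ by (13). Therefore

$$d_n^2\le C\sigma^{0.024-2\kappa}+C\sigma^2\sum_{i<n}(n-i)^{-1/2}d_i^2 .$$

Since $\sigma^2\mathcal T^{1/2}\le C$, the singular Gronwall inequality yields

$$d_n\le C\sigma^{0.012-\kappa}.\tag{19}$$

Use (18) and (19), with $q$ large, on a grid of mesh about $\sigma$ in $\mathbb T_L$. There are only polynomially many times and pairs of grid points. Between grid points use $|\partial_y\vartheta_n|\le C\varepsilon$ and (14). Together with the lower bound in (12), this shows that w.o.p., for all $n\le\tau\wedge\mathcal T$ and all $y,b$,

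$$|\nabla_b\vartheta_n(y)|\le C\sigma^{1-3\kappa}\langle b\rangle^{1/2},\qquad|\bar Z_n(y)-\mathsf Z_n(y)|\le\sigma^{0.011}.\tag{20}$$

### 5.4 The chain does not stop

**Lemma 9.** *If (14) and (20) hold and $\sigma$ is small, then $\tau>\mathcal T$.*

*Proof.* Suppose $n=\tau\le\mathcal T$. By (14) and (20), $\bar Z_n$ takes values in $[\sigma^\kappa,\sigma^{-\kappa}]$. It therefore suffices to show that $u_n\in\mathcal G(\varepsilon)$.

Let $l$ be a large integer, independent of $\sigma$. If $n<l$, Lemma 3 gives $u_n\in\mathcal G(C^l\sigma^{1-\kappa})\subset\mathcal G(\varepsilon)$.

Otherwise $u_{n-l}\in\mathcal G(\varepsilon)$. Fix $y_0$, and translate so that $y_0=0$ and $u_{n-l}$ is centred. Use Lemmas 2 and 3 with the weights $\langle y\rangle^\beta$. Applying (7) with $k=2$ at each of the $l$ steps gives, in weight $1$,

$$u_n-m=S^l(u_{n-l}-m)+O_l(\sigma^{1-\kappa}+\varepsilon^2).$$

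By (6) with $\beta=\frac12$ and $b=1$, there is $a=O_l(\varepsilon)$ such that

$$\|u_n-m(\cdot-a)\|_1\le Cl^{-1/4}\varepsilon+o(\varepsilon),$$

where $C$ does not depend on $l$. The same bound, with a larger $C$, then holds for $|\vartheta_n(y)-a|$ when $|y|\le1$. It therefore also holds for the $\mathcal C^{-\alpha}$ norm of $u_n-m_{\vartheta_n}$ on this strip. Since $y_0$ was arbitrary, choosing $l$ large gives

$$\|u_n-m_{\vartheta_n}\|_0\le\varepsilon/2.$$

Take $\theta=\varrho*\vartheta_n$. By (20), the functions $\theta-\vartheta_n$, $\theta'$ and $\theta''$, and the $\frac12$-Hölder seminorm of $\theta$, are all $O(\sigma^{1-3\kappa})=o(\varepsilon)$. Hence $u_n\in\mathcal G(\varepsilon)$, a contradiction. ∎

By Lemma 1(a), w.o.p. the noise is not truncated in any of the first $\mathcal T$ steps. By (3), restarting $X$ at integer times does not change the renormalised equation; this is the usual Markov property [TW]. The steps therefore concatenate to a solution $u^\circ$ driven by $\xi^\circ$. By Lemma 3, $\|u^\circ(t)-m_{\vartheta_n}\|_0\le C\varepsilon$ for $t\in[n,n+1]$.

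Put $c_2=\rho_2$ and $c_4=\rho_4-\lambda\rho_2^2/2$. Then

$$\vartheta_n=\lambda^{-1}\log\bar Z_n+n\lambda^{-1}\log(1+\lambda\rho)=\lambda^{-1}\log\bar Z_n+n(c_\sigma-c)+O(\sigma^2).$$

Combining this with (14) and (20), we obtain w.o.p.

$$\sup_{t\le\mathcal T}\big\|u^\circ(t)-m\big(x-(c_\sigma-c)t-h^\circ(\sigma^4t,\sigma^2y)\big)\big\|_0\le C\sigma^{0.011-\kappa}.\tag{21}$$

### 5.5 The case $\lambda=0$

Put $A_n=\vartheta_n+K(\cdot\,;u_n)-n\rho$, and let $\tau$ be the first exit time from $\mathcal G(\varepsilon)$. Then (9) gives (15) with $\bar Z_n=1$ and $\varsigma=\sigma\sqrt D$. Lemma 8 and the bounds on $\mathcal E_n$ hold with the same proofs.

Let $h^\circ(\sigma^4t,\sigma^2y)$ be the solution of the additive heat equation driven by $\varsigma W$. Then (16) and (17) directly give (20), with the second quantity replaced by $|\vartheta_n(y)-n\rho-h^\circ(\sigma^4n,\sigma^2y)|$. Lemma 9 and (21) follow as before.

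## 6. Removing the periodisation

**Lemma 10.** *W.o.p., $\sup_{t\le\mathcal T}\|u(t)-u^\circ(t)\|_{L^2(|z|\le2\sigma^{-5})}\le\sigma$.*

*Proof.* The two noises and the two initial conditions agree on $\{|z|<\Lambda/4\}$. By (3), in this disc $v=u-u^\circ$ is a function that solves

$$\partial_tv=\Delta v+c\,\partial_xv-v^3+\Gamma_2v^2+\Gamma_1v,\qquad v(0)=0,$$

where $\Gamma_2=-3u^\circ$ and $\Gamma_1=1-3\,{:}(u^\circ)^2{:}$. By Lemmas 3 and 9, w.o.p. we have, for $t\in(n,n+1]$ and $n<\mathcal T$,

$$\|\Gamma_2(t)\|_0\le C,\qquad\|\Gamma_1(t)\|_0\le C(t-n)^{-4\alpha}.$$

Use the identity $\Gamma=e^{s\Delta}\Gamma-\operatorname{div}\int_0^s\nabla e^{s'\Delta}\Gamma\,ds'$ with a small fixed $s$. It gives $\Gamma_i=a_i+\operatorname{div}b_i$, where

$$|a_2|\le C,\qquad|b_2|\le\tfrac1{10},\qquad|a_1|+|b_1|\le C\|\Gamma_1\|_0.$$

Let $\chi$ be a smooth cutoff supported in the disc, equal to $1$ on $\{|z|\le\Lambda/8\}$, with $|\nabla\chi|\le1$. Put $\omega=\chi^4e^{-\langle z\rangle}$ and $\nu=|\nabla\chi|^4e^{-\langle z\rangle}$. Then $|\nabla\omega|\le\omega+4\omega^{3/4}\nu^{1/4}$.

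By interior Schauder estimates $v$ is $C^1$ in space, so we may test its equation with $\omega v$:

$$\frac12\frac d{dt}\int\omega v^2+\int\omega(|\nabla v|^2+v^4)=\int\big(c\,\omega v\,\partial_xv-v\nabla\omega\cdot\nabla v\big)+\sum_{i=1}^2\int\big(a_i\omega v^{i+1}-b_i\cdot\nabla(\omega v^{i+1})\big).$$

The only term on the right of the same strength as the dissipation is

$$3|b_2|\,\omega v^2|\nabla v|\le\tfrac3{20}\,\omega(v^4+|\nabla v|^2).$$

Young's inequality, applied to the other terms, gives

$$\frac d{dt}\int\omega v^2\le C(1+\|\Gamma_1\|_0^2)\int\omega v^2+C\int\nu .$$

Since $8\alpha<1$, Gronwall's inequality yields $\int\omega v^2\le C\exp(C\mathcal T-\Lambda/10)$. The claim follows because $\Lambda=\sigma^{-6}$. ∎

**Proof of the Theorem.** On the cylinder, take $h=h^\circ$. The estimate follows from (21) and Lemma 10, after returning to the original frame.

In the plane, extend $W$ from $[-L/2,L/2)$ to a white noise on $\mathbb R$, using independent noise outside this interval. Let $h$ solve (2) with the rescaled noise and the original $h_0$. In macroscopic variables, $h$ and $h^\circ$ have the same data and noise on $\{|y|\le\sigma^{-4}/4\}$. Put

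$$e(t)=\sup_ye^{-|y|}\big\|e^{\lambda h(t,y)}-e^{\lambda h^\circ(t,y)}\big\|_{L^q}^2,$$

using $h-h^\circ$ instead if $\lambda=0$. The mild equations, the moment bounds and the Gaussian tails of $p_t$ give

$$e(t)\le Ce^{-\sigma^{-4}/4}+C\int_0^t(t-s)^{-1/2}e(s)\,ds .$$

Hence $e(t)\le Ce^{-\sigma^{-4}/4}$ for $t\le T$. The grid argument used for (20), with (13) and (14), now shows that w.o.p. $|h-h^\circ|\le\sigma^{1/4}$ on $[0,T]\times\{|y|\le\sigma^{-3}\}$. Together with (21) and Lemma 10, this proves the estimate in the plane.

Finally let $\mu=0$. Then $m(x)=-\tanh(x/\sqrt2)$, so $D=\|m'\|_{L^2}^{-2}=3/(2\sqrt2)$. Take $h_0=0$ and apply the estimate both to $u$ and to $-u(t,-x,y)$, which also solves (1) with a white noise. Comparing the two front positions at time $\sigma^{-4}$ shows that the deterministic number $2c_\sigma\sigma^{-4}$ equals, up to $o(1)$ in probability, a sum of two centred variables of bounded variance. Hence $c_\sigma\sigma^{-4}\to0$, that is, $c_2=c_4=0$. ∎
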